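\documentclass[11pt,reqno]{amsart}
\usepackage[hmargin=3cm,vmargin=3.3cm]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\bl}{{\boldsymbol\ell}}
\newcommand{\by}{{\boldsymbol y}}
\newcommand{\bW}{\mathbf W}
\newcommand{\bI}{\mathbf I}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\ep}{\varepsilon}
\newcommand{\Nin}{N_{\rm in}}
\newcommand{\fp}{\mathrm{f.p.}\!}
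\DeclareMathOperator{\DV}{div}
\DeclareMathOperator{\var}{var}

\begin{document}
\title[Non-existence of pure multi-solitons]{Non-existence of pure multi-solitons\\ for the $5$D energy critical wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every collision of ground state solitons with distinct speeds is inelastic for the focusing energy critical wave equation in dimension $5$. More precisely, a solution which converges in the energy space to a sum of $K\geq2$ solitons as $t\to+\infty$ is never a multi-soliton as $t\to-\infty$. There is no assumption on the number of solitons, their signs, scales or positions, and no rate of convergence is required.

For two solitons, including the dipole, and for any number of solitons with non-collinear speeds, we also bound the radiated energy from below.
\end{abstract}

\maketitle

\section{Introduction}

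This paper is about the collision of solitons for the focusing energy critical wave equation in 5D
\begin{equation}\label{eq:NW}
\partial_t^2u-\Delta u-|u|^{\frac43}u=0,\quad (t,x)\in\RR\times\RR^5.
\end{equation}
Solutions are those of the local Cauchy theory \cite{KM}: the pair $(u,\partial_tu)$ is continuous in time with values in $\dot H^1\times L^2$, and $u\in L^{7/3}_{\rm loc}L^{14/3}$. They conserve the energy
\[
E(u,\partial_tu)=\int \frac12(\partial_tu)^2+\frac12|\nabla u|^2-\frac3{10}|u|^{\frac{10}3}.
\]
The ground state $W(x)=(1+|x|^2/15)^{-3/2}$ is a stationary solution. Its Lorentz transforms are the traveling waves $W_\bl(x-\bl t)$, where $|\bl|<1$ and
\[
W_\bl(x)=\biggl(1+\frac1{15}\Bigl(|x|^2+\frac{(\bl\cdot x)^2}{1-|\bl|^2}\Bigr)\biggr)^{-\frac32}.
\]
We call a solution $u$ a \emph{multi-soliton at $+\infty$} if there are $K\geq1$, signs $\epsilon_k$, scales $\lambda_k^\infty>0$, positions $\by_k^\infty\in\RR^5$ and distinct speeds $\bl_k$ such that
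\begin{equation}\label{eq:ms}
\lim_{t\to+\infty}\Bigl\|\nabla_{t,x}\Bigl(u-\sum_{k=1}^KW_k^\infty\Bigr)(t)\Bigr\|_{L^2}=0,\quad
W_k^\infty=\frac{\epsilon_k}{(\lambda_k^\infty)^{\frac32}}W_{\bl_k}\Bigl(\frac{x-\bl_kt-\by_k^\infty}{\lambda_k^\infty}\Bigr).
\end{equation}
Multi-solitons at $-\infty$ are defined in the same way. After the constructions in \cite{MM1,Yu}, Martel and Merle \cite{MM3} showed that multi-solitons at $+\infty$ exist for every choice of parameters. A global solution which is a multi-soliton at both ends, with $K\geq 2$, would describe an elastic collision, as in integrable models. Our main result is that there is no such solution.

\begin{theorem}[No elastic collision]\label{th:1}
Let $u$ be a multi-soliton at $+\infty$ with $K\geq2$ solitons. Then $u$ is not a multi-soliton at $-\infty$, for any number of solitons and any parameters.
\end{theorem}

The known results on this question are due to Martel and Merle.
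\begin{itemize}
\item In \cite{MM2}, they constructed a two-soliton whose collision is inelastic, for all parameters except the \emph{dipole} (equal scales and opposite signs), which they left open.
\item In \cite[Corollary 1]{MM3}, they proved inelasticity for the $K$-soliton constructed there, under a non-vanishing condition. In the notation introduced below, it reads
\begin{equation}\label{eq:nv}
\sum_k\lambda_k^\infty\,\Phi_k(p_k)\neq0.
\end{equation}
\item In \cite{MM4}, for collinear speeds, they classified the solutions for which \eqref{eq:ms} holds at the rate $t^{-\frac12-\delta}$. This makes \cite{MM2} applicable to all such solutions.
\end{itemize}
The sum in \eqref{eq:nv} is the coefficient of the leading term of the radiation. It is a single number, and it can vanish when the signs are mixed. Theorem~\ref{th:1} removes this condition, and it applies to every solution satisfying \eqref{eq:ms}.

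\medskip

In most cases we prove more, with no assumption on the behavior of $u$ for negative times. By finite speed of propagation, $u$ is well defined in the region $t+|x|>A$ for $A$ large, even if it is not global (see Lemma~\ref{le:ext}). We say that the speeds are \emph{collinear} if they lie on one affine line.

\begin{theorem}[Dispersion as $t\to-\infty$]\label{th:2}
Let $u$ be a multi-soliton at $+\infty$. Assume that $K=2$, or that the speeds are not collinear. Then there exists $C>0$ such that, for all $A$ large enough,
\[
\liminf_{t\to-\infty}\|\nabla_{t,x}u(t)\|_{L^2(|x|>|t|+A)}\geq CA^{-\frac72}.
\]
\end{theorem}

\begin{remark}
Under \eqref{eq:nv}, the lower bound in \cite{MM2,MM3} is $A^{-5/2}$. Theorem~\ref{th:2} comes from the next term of the radiation. This term depends on the direction, and we show that it cannot vanish identically. For $K\geq3$ collinear speeds, our proof of Theorem~\ref{th:1} uses both senses of time and gives no quantitative bound. We do not consider excited states or solitons with equal speeds.
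\end{remark}

\begin{remark}
Inelasticity for a non-integrable equation was proved for the quartic gKdV equation, in an asymptotic regime, in \cite{MMan}. For radial solutions of critical wave equations, the absence of elastic collisions is closely tied to the proofs of soliton resolution in \cite{DKM,JL}. We refer to \cite{MM2} for further references and for the role of the question in the non-radial case.
\end{remark}

\subsection*{Outline of the proof}
In Sections~\ref{S:2} and \ref{S:3}, we obtain the asymptotics of an arbitrary solution satisfying \eqref{eq:ms}. Conservation of energy and convergence of the positions first force the remainder to be square integrable in time. We then use a variant of the functional of \cite{MM3}, cut off at the light cone so that it is defined on the energy space.

In Section~\ref{S:4}, we measure the radiation by integrating $|u|^{4/3}u$ against free waves at a large scale $R$. This replaces the channels of energy used in \cite{MM2}.

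In Section~\ref{S:5}, the speeds are collinear. If there is no radiation, the corrections to the scale and position of each soliton must have the same expansion in powers of $1/t$ at $+\infty$ and at $-\infty$. This is an instance of the matching across spatial infinity familiar in physics \cite{St}. The interaction gives these corrections opposite signs at the two ends, so they vanish. The solitons then define an equilibrium of point charges, which we exclude by a maximum principle.

In Section~\ref{S:6}, we prove Theorem~\ref{th:2}. The relevant term is an integral of the nonlinear interaction over a null hyperplane. Related quantities govern late time tails in odd dimensions \cite{LO}. We do not compute this integral. Instead we continue it to complex hyperplanes, in the manner of Picard--Lefschetz theory \cite{Ph,Va}. The exponent $\frac73$ produces cube roots of unity. Modulo $1-e^{2i\pi/3}$, the monodromy is that of an explicit two-soliton integral, and this is enough to conclude.

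\subsection*{Notation}
The indices $k,m$ range over $\{1,\dots,K\}$. We set $f(u)=|u|^{\frac43}u$, $F(u)=\frac3{10}|u|^{\frac{10}3}$ and $\Box=\partial_t^2-\Delta$. For $X=(t,x)$ and $X'=(t',x')$, let $\langle X,X'\rangle=-tt'+x\cdot x'$, extended bilinearly to $\CC^6$. Let
\[
\gamma_k=(1-|\bl_k|^2)^{-\frac12},\quad p_k=\gamma_k(1,\bl_k),\quad \tau_k=-\langle p_k,X\rangle,\quad r_k^2=\langle X,X\rangle+\tau_k^2.
\]
Thus $\tau_k$ and $r_k$ are the time and the radius in the rest frame of the $k$th soliton. We call $\RR p_k$ the $k$th \emph{line}. The far fields of the solitons and their interaction are
\begin{gather*}
\phi_k=c_kr_k^{-3},\quad c_k=\epsilon_k(15\lambda_k^\infty)^{\frac32},\\
\phi=\sum_k\phi_k,\quad \Phi_k=\phi-\phi_k,\quad S=f(\phi)-\sum_kf(\phi_k).
\end{gather*}
We also set
\[
\xi_k=x-\bl_kt,\quad q_k=(1+|\xi_k|^2)^{-\frac12},\quad q=\sum_kq_k,\quad A_k=\partial_t+\bl_k\cdot\nabla.
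\]
Fix $\sigma>0$ such that $100\sigma$ is less than all the numbers $1-|\bl_k|$ and $|\bl_k-\bl_m|$, $k\ne m$. Let $B_k=\{|\xi_k|<\sigma t\}$ and $\varphi_k=\varphi(\xi_k/\sigma t)$, where $0\le\varphi\le1$ is smooth, equal to $1$ for $|x|<1$ and to $0$ for $|x|>2$. We write $\|v\|_{\cS(\cO)}=\|\mathbf 1_\cO v\|_{L^{7/3}_tL^{14/3}_x}$.

The number $\delta>0$ is arbitrarily small and may change from line to line. Implicit constants may depend on $u$ and $\delta$. The Hardy and Sobolev inequalities are used without mention.

\section{Soliton interactions}\label{S:2}

In Sections~\ref{S:2}--\ref{S:4}, $u$ is a multi-soliton at $+\infty$. In Sections~\ref{S:2} and~\ref{S:3}, $t$ is large.

\subsection{Modulation}
Let $W_k$ be defined as $W_k^\infty$, with parameters $a_k=(\lambda_k,\by_k)$ instead of $a_k^\infty=(\lambda_k^\infty,\by_k^\infty)$. Set
\[
\bW=\sum_kW_k,\quad Z_k=\frac{\partial W_k}{\partial a_k},\quad \cL_k=-\Delta+(\bl_k\cdot\nabla)^2-f'(W_k),
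\]
so that $\cL_kZ_k=0$. By the implicit function theorem, there are $\cC^1$ functions $a_k(t)\to a_k^\infty$ such that
\[
\ep=u-\bW,\quad \eta=\partial_tu+\sum_k\bl_k\cdot\nabla W_k
\]
satisfy $\int\ep f'(W_k)Z_k=0$ and $N:=\|(\ep,\eta)\|_{\dot H^1\times L^2}\to0$. With
\[
M_k=\dot a_k\cdot Z_k,\quad g=f(\bW+\ep)-f(\bW),\quad \bI=f(\bW)-\sum_kf(W_k),
\]
the equation becomes
\begin{equation}\label{eq:sys}
\partial_t\ep=\eta-\sum_kM_k,\qquad \partial_t\eta=\Delta\ep+g+\bI+\sum_k\bl_k\cdot\nabla M_k.
\end{equation}
Taylor's formula gives
\begin{equation}\label{eq:I}
|\bI|\lesssim\sum_{k\neq m}q_k^4q_m^3\lesssim t^{-3}q^4,\qquad
\bI=f'(W_k)\sum_{m\neq k}W_m+O(t^{-6}q_k)\ \text{ on }B_k.
\end{equation}
Setting $G=F(\bW+\ep)-F(\bW)-f(\bW)\ep$ and $V=\sum_kf'(W_k)$, it also gives
\begin{equation}\label{eq:nl}
\begin{gathered}
|g-f'(\bW)\ep|\lesssim q\ep^2+|\ep|^{\frac73},\qquad \int|f'(\bW)-f'(W_k)|\,q_k^3|\ep|\lesssim t^{-3}N,\\
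\|\ep g-V\ep^2\|_{L^1}+\|2G-V\ep^2\|_{L^1}\lesssim N^3+t^{-2}N^2.
\end{gathered}
\end{equation}

We use the following facts from \cite[\S2]{MM1} and \cite[Lemma 2.2]{MM2}. In the frame moving at speed $\bl_k$, the adjoint of the linearized flow at $W_k$ has two Schwartz eigenfunctions $\vec Z_k^\pm$, with eigenvalues $\pm\nu_k$. Here $\nu_k\gamma_k\lambda_k$ is a positive constant. These functions are orthogonal to $(Z_k,-\bl_k\cdot\nabla Z_k)$. Moreover, there is $\mu_0>0$ such that for all small $\alpha\geq0$ and all $\vec v=(v,w)\in\dot H^1\times L^2$,
\begin{multline}\label{eq:co}
\int q_k^\alpha\bigl(|\nabla v|^2+w^2+2w\,\bl_k\cdot\nabla v\bigr)-\int f'(W_k)v^2\\
\geq\mu_0\int q_k^\alpha(|\nabla v|^2+w^2)-\frac1{\mu_0}\Bigl(\Bigl|\int vf'(W_k)Z_k\Bigr|^2+\sum_\pm(\vec v,\vec Z_k^\pm)_{L^2}^2\Bigr).
\end{multline}
In these references the weight is translated and rescaled with $W_k$. This changes it only by a factor $1+O(\alpha)$.

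Let $\eta_k=\eta+\bl_k\cdot\nabla\ep$ and $z_k^\pm=((\ep,\eta),\vec Z_k^\pm)_{L^2}$. Differentiating $z_k^\pm$ and the orthogonality conditions, we obtain
\begin{equation}\label{eq:mod}
|\dot a|\lesssim\sum_k\|q_k\eta_k\|_{L^2},\qquad
|\dot z_k^\pm\mp\nu_kz_k^\pm|\lesssim N^2+t^{-1}N+\|\bI\|_{L^2}.
\end{equation}

\subsection{Asymptotics of the parameters}
The next result is proved in Section~\ref{S:3}.

\begin{proposition}[Decay of the remainder]\label{pr:dec}
If $\|\bI\|_{L^2}\lesssim t^{-1-\kappa}$ for some $\kappa\in[2,3]$, then $N\lesssim t^{-\kappa+\delta}$.
\end{proposition}

We say that the configuration is \emph{balanced} if $\Phi_k(p_k)=0$ for all $k$.

\begin{proposition}\label{pr:as}
Let $\kappa=2$, or let $\kappa=3$ and assume that the configuration is balanced. Then
\begin{equation}\label{eq:rates}
N\lesssim t^{-\kappa+\delta},\quad |a-a^\infty|\lesssim t^{1-\kappa+\delta},\quad \|\ep\|_{\cS(t>R)}^{7/3}\lesssim R^{1-\frac73\kappa+\delta}.
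\end{equation}
Moreover, there are numbers $\beta_k\neq0$ and invertible matrices $\mathsf B_k$, depending only on $(p_k,c_k)$, such that
\begin{align}
\lambda_k-\lambda_k^\infty&=\beta_k\Phi_k(p_k)t^{-1}+o(t^{-1}),\quad \by_k-\by_k^\infty=o(t^{-1})&&\text{in all cases},\label{eq:la}\\
\by_k-\by_k^\infty&=\mathsf B_k\nabla\Phi_k(p_k)t^{-2}+o(t^{-2})&&\text{in the balanced case}.\label{eq:y}
\end{align}
\end{proposition}

\begin{proof}
\emph{Proof of \eqref{eq:rates}.} For $\kappa=2$, the first two bounds follow from \eqref{eq:I}, Proposition~\ref{pr:dec} and \eqref{eq:mod}. By \eqref{eq:I}, we then have on $\RR^5$
\begin{equation}\label{eq:I2}
\bI=\sum_k\Phi_k(t,\bl_kt)f'(W_k)+O(t^{-4+\delta}q^3).
\end{equation}
In the balanced case, $\|\bI\|_{L^2}\lesssim t^{-4+\delta}$, and we apply Proposition~\ref{pr:dec} again. The Strichartz estimate for \eqref{eq:sys} and a continuity argument give $\|\ep\|_{\cS(n<t<n+1)}\lesssim n^{-\kappa+\delta}$. Summing over $n$ gives the third bound.

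\emph{Equation of the parameters.} Fix $k$ and write $\by_k$ in an orthonormal basis whose first vector is parallel to $\bl_k$. Let $Z$ be the component of $Z_k$ associated with a component $a_{k,i}$ of $a_k$. Set $\hat Z=\gamma_k^2\,\bl_k\cdot(\xi_k-\by_k)\,Z$, so that $\cL_k\hat Z=-2\bl_k\cdot\nabla Z$. By parity, scale invariance of $\|\bl_k\cdot\nabla W_k\|_{L^2}$ and integration by parts,
\[
\int Z\,\bl_k\cdot\nabla M_k=0,\qquad \int\bigl(ZM_k-2\hat Z\,\bl_k\cdot\nabla M_k\bigr)=\gamma_k^2\|Z\|_{L^2}^2\,\dot a_{k,i}.
\]
For a function $Y$, let $J(Y)=\int(\eta Y+\ep\,\bl_k\cdot\nabla Y)$. By \eqref{eq:sys},
\[
\frac d{dt}J(Y)=J(A_kY)-\int\ep\cL_kY+\int\Bigl(\bI+g-f'(W_k)\ep+\sum_m(\bl_k+\bl_m)\cdot\nabla M_m\Bigr)Y.
\]
Set $\hat J=J(\varphi_k\hat Z)+\int\ep\varphi_kZ$, so that $|\hat J|\lesssim t^{\frac12}N$. We use \eqref{eq:nl}, $|\dot a|\lesssim N$, $|Z|\lesssim q_k^3$, $|\hat Z|\lesssim q_k^2$, and $\int q_k^3q_m^4\lesssim t^{-2}$ for $m\neq k$. This gives
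\begin{align*}
\frac d{dt}J(Z)&=\int\bI Z+O(t^{-2}N+N^2),\\
\frac d{dt}\hat J&=J(Z)-\gamma_k^2\|Z\|_{L^2}^2\,\dot a_{k,i}+O\bigl(t^{-\frac12}N+t^{\frac12}N^2+t^{\frac12}\|\bI\|_{L^2}\bigr),
\end{align*}
where the term $t^{-\frac12}N$ accounts for the cut-off. The norm $\|Z\|_{L^2}$ is constant in time. Integrating from $+\infty$, we find
\[
\gamma_k^2\|Z\|_{L^2}^2(a_{k,i}-a_{k,i}^\infty)(t)=\int_t^\infty(s-t)\Bigl(\int\bI Z\Bigr)(s)\,ds+O(t^{\frac12-\kappa+\delta}).
\]
By \eqref{eq:I2} for the scale, and by \eqref{eq:I} and a Taylor expansion of $\sum_{m\neq k}W_m$ for the position,
\begin{align*}
\int\bI\,\partial_{\lambda_k}W_k&=\frac3{2\lambda_k^\infty}\Phi_k(t,\bl_kt)\int f(W_k^\infty)+O(t^{-4+\delta}),\\
\int\bI\,\partial_{\by_k}W_k&=\nabla\Phi_k(t,\bl_kt)\int f(W_k^\infty)+O(t^{-5+\delta}).
\end{align*}
Since $\Phi_k$ is homogeneous of degree $-3$, this proves \eqref{eq:la} and \eqref{eq:y}.
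\end{proof}

\section{Energy estimates}\label{S:3}

We prove Proposition~\ref{pr:dec}. The identities below are justified by regularization, since $f(u)\in L^1_{\rm loc}L^2$.

\subsection{Square integrability of the remainder}

\begin{lemma}\label{le:L2}
It holds $\int^\infty N^2\,dt<\infty$.
\end{lemma}

\begin{proof}
For two functions of time, we write $h_1\approx h_2$ if
\[
h_1-h_2=B'+o(N^2)+O(t^{-\frac54})\quad\text{for some $B$ with}\quad |B|\lesssim1+t^{\frac34}N^2.
\]
Let $\chi_k^{1/2}$ be a smooth cut-off function of $\log|\xi_k|/\log t$, equal to $1$ for $|\xi_k|\leq t^{1/2}$ and to $0$ for $|\xi_k|\geq t^{3/4}$. Then $|\xi_k||\nabla_{t,x}\chi_k^{1/2}|\lesssim1/\log t$, and
\[
\int_{t^{1/2}<|\xi_k|<t^{3/4}}\Bigl(|\nabla_{t,x}u|^2+\frac{u^2}{|\xi_k|^2}+|u|^{\frac{10}3}\Bigr)\lesssim N^2+t^{-\frac32}.
\]
Hence the terms containing derivatives of $\chi_k$ below are admissible errors. Let $e$ be the energy density of $u$. Set
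\begin{gather*}
e_k=e+\partial_tu\,\bl_k\cdot\nabla u=\tfrac12\bigl((A_ku)^2+|\nabla u|^2-(\bl_k\cdot\nabla u)^2\bigr)-F(u),\qquad D^2=\sum_k\int\chi_k\eta_k^2,\\
\mathcal Q_k=\int\chi_k\bigl(|\nabla\ep|^2-(\bl_k\cdot\nabla\ep)^2-f'(W_k)\ep^2\bigr),\qquad
\mathcal Q_0=\int\Bigl(1-\sum_k\chi_k\Bigr)(|\nabla\ep|^2+\eta^2).
\end{gather*}

\emph{Virial identity.} Differentiating $\int\chi_k(\xi_k\cdot\nabla u+\frac32u)\partial_tu$ and $\int\chi_k(\bl_k\cdot\xi_k)e_k$, we get
\[
\int\chi_kA_ku\,(A_ku-\bl_k\cdot\nabla u)\approx0,\qquad \int\chi_kA_ku\,\bigl(|\bl_k|^2A_ku+\gamma_k^{-2}\bl_k\cdot\nabla u\bigr)\approx0.
\]
Thus $\int\chi_k(A_ku)^2\approx0$. Since $A_ku=\eta_k+O(t^{-4})$ on the support of $\chi_k$, we obtain $D^2\approx0$.

\emph{Quadratic forms near the solitons.} By \eqref{eq:mod}, $|\dot a|\lesssim D+o(N)$. Differentiating $\int\chi_k\ep\eta$ and using $\eta^2-(\bl_k\cdot\nabla\ep)^2=\eta_k(\eta-\bl_k\cdot\nabla\ep)$, we get $\mathcal Q_k\approx O(DN)$. Differentiating $\sum_k((z_k^+)^2-(z_k^-)^2)$, we get $\sum_{k,\pm}\nu_k(z_k^\pm)^2\approx0$.

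\emph{Energy away from the solitons.} Differentiating $\int\chi_k(\bl_k\cdot\xi_k)e$, we get $\int\chi_ke_k\approx\gamma_k^{-2}\int\chi_ke$. The soliton is a critical point of $\int e_k$, with critical value $E(W,0)/\gamma_k$. Therefore
\[
\int\chi_ke_k=\frac{E(W,0)}{\gamma_k}+\frac12\mathcal Q_k+\frac12\int\chi_k\eta_k^2+O\bigl(N^3+t^{-\frac34}N+t^{-\frac32}\bigr).
\]
Since $t^{-3/4}N\leq t^{-1/4}N^2+t^{-5/4}$, it follows that $\int\chi_ke\approx\gamma_kE(W,0)+O(DN)$. By \eqref{eq:ms} and conservation of energy, $\int e=\sum_k\gamma_kE(W,0)$. Hence
\[
\tfrac12\mathcal Q_0\approx\int\Bigl(1-\sum_k\chi_k\Bigr)e\approx O(DN).
\]

\emph{Conclusion.} We apply \eqref{eq:co} with $\alpha=0$ to $\chi_k^{1/2}(\ep,\eta)$. This gives
\[
N^2\lesssim\mathcal Q_0+\sum_k\mathcal Q_k+D^2+C|z|^2.
\]
Let $Y(t)=\int_T^tN^2$ with $T$ large. Integrating the above relations and using the Cauchy--Schwarz inequality for $\int DN$, we obtain $Y\leq C+Ct^{\frac34}Y'$. If $Y$ exceeded $2C$ at some time, it would then grow at least like $\exp(ct^{1/4})$. This is impossible because $N$ is bounded.
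\end{proof}

\subsection{Energy functionals}
Given weights $\rho,h$ and a vector field $\chi$, we set $\mathsf e=\frac12(\eta^2+|\nabla\ep|^2)-G$ and
\[
\cH[\rho,\chi,h]=\int\rho\,\mathsf e+\eta\,\chi\cdot\nabla\ep+h\ep\eta.
\]
We also set
\begin{align*}
\cB[\rho,\chi,h]=\int\Bigl\{&\mathsf e\,\partial_t\rho+\eta(\partial_t\chi-\nabla\rho)\cdot\nabla\ep-\sum_{i,j}\partial_i\chi_j\,\partial_i\ep\,\partial_j\ep
-\Bigl(\frac{\eta^2-|\nabla\ep|^2}2+G\Bigr)\DV\chi\\
&+h(\eta^2-|\nabla\ep|^2+\ep g)+\ep(\eta\,\partial_th-\nabla h\cdot\nabla\ep)\Bigr\}.
\end{align*}

\begin{lemma}\label{le:id}
Let $\rho_0(t)>0$ and $w_k=(|\rho-\rho_0|+|\chi-\rho_0\bl_k|)q_k^4+|h|q_k^3$. Then
\begin{align*}
|\cH'-\cB|&\lesssim\int|\bI|\,|\rho\eta+\chi\cdot\nabla\ep+h\ep|+\rho_0t^{-3}N^2\\
&\quad+\sum_k\int w_k\Bigl(|\dot a|\bigl(|\eta|+|\nabla\ep|+q|\ep|\bigr)+q\ep^2+|\ep|^{\frac73}\Bigr).
\end{align*}
\end{lemma}

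\begin{proof}
By \eqref{eq:sys} and integration by parts, $\cH'-\cB$ is the sum of $\int\bI(\rho\eta+\chi\cdot\nabla\ep+h\ep)$ and, for each $k$, of
\begin{multline*}
\int\Bigl\{(\rho\bl_k-\chi)\cdot\bigl(\eta\nabla M_k+(g-f'(\bW)\ep)\nabla W_k\bigr)+h(\ep\,\bl_k\cdot\nabla M_k-\eta M_k)\\
+(\bl_k\cdot\nabla M_k)\,\chi\cdot\nabla\ep-\rho\nabla M_k\cdot\nabla\ep+\rho f'(\bW)M_k\ep\Bigr\}.
\end{multline*}
Replace $(\rho,\chi,h)$ by $(\rho_0,\rho_0\bl_k,0)$ in this integral. Since $\cL_kM_k=0$, it becomes $\rho_0\int(f'(\bW)-f'(W_k))M_k\ep$. This term and the error made in the replacement are estimated by \eqref{eq:nl}.
\end{proof}

Let $0<\alpha<\frac16$ be small, to be fixed. Set $\tilde q_k=q_k^\alpha\varphi_k=q_k^\alpha+O(t^{-\alpha})$ and
\[
N_\alpha^2=\sum_k\int q_k^\alpha(\eta^2+|\nabla\ep|^2),\qquad \Nin^2=\int_{|x|<(1-\sigma)t}(\eta^2+|\nabla\ep|^2).
\]
Note that $|\dot a|^2+\int q^{2+\alpha}\ep^2\lesssim N_\alpha^2$, uniformly in $\alpha$.

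\begin{lemma}\label{le:H0}
It holds $N\lesssim t^{-\frac12}$ and
\begin{equation}\label{eq:H0}
N^2\lesssim|z|^2+\int_t^\infty\bigl(s^{-1}\Nin^2+s^{-1}N^3+s^{-\frac32}N^2+N\|\bI\|_{L^2}\bigr)ds.
\end{equation}
\end{lemma}

\begin{proof}
Let $\cH_0=\cH[1,\sum_k\bl_k\varphi_k,0]$. We apply Lemma~\ref{le:id} with $\rho_0=1$. Here $w_k\lesssim q_k^4$ vanishes on $B_k$. The derivatives of $\chi$ are $O(t^{-1})$ and are supported in $\{|x|<(1-\sigma)t\}\setminus\bigcup_kB_k$. Thus $|\cH_0'|$ is bounded by the integrand in \eqref{eq:H0}. Moreover, $\cH_0\to0$ as $t\to+\infty$.

For the coercivity, write $1=\sum_k\tilde q_k+(1-\sum_k\tilde q_k)$. We use \eqref{eq:nl} and \eqref{eq:co} for the first part and the potential term. We use $|\chi|\leq\max_k|\bl_k|<1$ for the second part. This gives $\cH_0\geq cN^2-C|z|^2$, and \eqref{eq:H0} follows.

By Lemma~\ref{le:L2} and \eqref{eq:H0}, $N^2\lesssim|z|^2+t^{-1}$. Hence $|\dot z_k^\pm\mp\nu_kz_k^\pm|\lesssim o(|z|)+t^{-1}$. We integrate $z_k^+$ from $+\infty$ and $z_k^-$ from a fixed large time. This gives $|z|\lesssim t^{-1}$, and so $N\lesssim t^{-1/2}$.
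\end{proof}

\subsection{Coercivity and variation of the dilation energy}
Let $\theta=\theta(t-|x|)$ be a smooth nondecreasing function of $t-|x|$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. We define
\[
\cH_1=\cH\Bigl[t\theta,\ \theta x-\sum_k\tilde q_k\xi_k,\ 2\theta-2\sum_k\tilde q_k\Bigr]+\int\theta'\ep^2.
\]
Inside the light cone, this is essentially the functional of \cite[\S3.2]{MM3}. By the trace inequality $\int_{|x|=r}\ep^2\lesssim r\|\nabla\ep\|_{L^2}^2$, we have $\int\theta'\ep^2\lesssim tN^2$ and $|\cH_1|\lesssim tN^2$.

\begin{lemma}\label{le:H1}
For $\alpha$ small enough, it holds
\begin{align}
\cH_1&\geq ct\Nin^2-Ct\bigl(t^{-\alpha}N^2+|z|^2\bigr),\label{eq:H1}\\
\cH_1'&\geq-C\bigl(t^{-\alpha}N^2+|z|^2+tN\|\bI\|_{L^2}\bigr).\label{eq:H2}
\end{align}
\end{lemma}

\begin{proof}
\emph{Coercivity.} The terms of $\cH_1$ containing $\tilde q_k$ are $O(t^{1-\alpha}N^2)$. Let $\tilde\eta=\eta+2\ep/t$. Since $\int\theta'\ep^2\geq t^{-1}\int\theta'|x|\ep^2=t^{-1}\int\theta\DV(x\ep^2)$, the other terms are bounded from below by
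\[
\frac t2\int\theta\Bigl(\tilde\eta^2+|\nabla\ep|^2+2\tilde\eta\,\frac xt\cdot\nabla\ep+\frac{6\ep^2}{t^2}\Bigr)-t\int\theta G.
\]
In the first integral, write $\theta=\sum_k\tilde q_k+(\theta-\sum_k\tilde q_k)$. Against $\tilde q_k$, we replace $x/t$ by $\bl_k$ and $\tilde\eta$ by $\eta$, with an error $O(t^{1-\alpha}N^2)$, and we use \eqref{eq:nl} and \eqref{eq:co}. The remaining weight is nonnegative. The quadratic form is nonnegative for $|x|\leq t$, and it controls $\eta^2+|\nabla\ep|^2$ for $|x|<(1-\sigma)t$. This proves \eqref{eq:H1}.

\emph{Error terms in $\cH_1'$.} Until $\alpha$ is fixed, constants do not depend on $\alpha$, and $t$ is large depending on $\alpha$. We apply Lemma~\ref{le:id} with $\rho_0=t$. On $B_k$, we have $\chi-t\bl_k=(1-q_k^\alpha)\xi_k$ and $h=2(1-q_k^\alpha)$, with $1-q_k^\alpha\lesssim\alpha q_k^{-1/10}$. Outside $B_k$, we have $w_k\lesssim q_k^3$. Thus $w_k\lesssim\alpha q_k^{29/10}$ everywhere, and
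\[
|\cH'-\cB|\lesssim\alpha N_\alpha^2+N^{\frac73}+t^{-2}N^2+tN\|\bI\|_{L^2}.
\]
By Lemma~\ref{le:H0}, $N^{7/3}\lesssim t^{-\alpha}N^2$.

\emph{Flux through the light cone.} Let $r=|x|$ and $\mathsf L=\eta+\partial_r\ep$. A direct computation gives
\begin{align*}
\cB[t\theta,\theta x,2\theta]&=\int\theta(2\ep g-6G)
+\int\theta'\Bigl(\frac{t+r}2\mathsf L^2+2\ep\mathsf L+\frac{t-r}2\bigl(|\nabla\ep|^2-(\partial_r\ep)^2-2G\bigr)\Bigr),\\
\frac d{dt}\int\theta'\ep^2&=\int\theta'\Bigl(2\ep\mathsf L+\frac4r\ep^2\Bigr)+O(t^{-\frac12}N^2).
\end{align*}
On the support of $\theta'$ we have $0\le t-r\le 1$, and so
\[
\frac{t+r}2\mathsf L^2+4\ep\mathsf L+\frac4r\ep^2\geq r\Bigl(\mathsf L+\frac{2\ep}r\Bigr)^2\geq0.
\]
By \eqref{eq:nl}, the sum of the two expressions above is at least $-\int V\ep^2-Ct^{-\frac12}N^2$.

\emph{Terms near the solitons.} Since $|\nabla_{t,x}\tilde q_k|\lesssim\alpha q_k^{1+\alpha}+t^{-\alpha}q_k$, we have
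\[
\cB[0,-\tilde q_k\xi_k,-2\tilde q_k]=\int\tilde q_k\Bigl(\frac{\eta^2+|\nabla\ep|^2}2+\eta\,\bl_k\cdot\nabla\ep+5G-2\ep g\Bigr)+O(\alpha N_\alpha^2+t^{-\alpha}N^2).
\]
Up to the same error, $\sum_k\int\tilde q_k(5G-2\ep g)=\frac12\int V\ep^2$. Adding all the contributions, we find half the sum over $k$ of the left-hand sides of \eqref{eq:co}. Therefore
\[
\cH_1'\geq\bigl(\tfrac12\mu_0-C\alpha\bigr)N_\alpha^2-C\bigl(t^{-\alpha}N^2+|z|^2+tN\|\bI\|_{L^2}\bigr),
\]
and it remains to fix $\alpha$ small.
\end{proof}

\subsection{Proof of Proposition~\ref{pr:dec}}
By Lemma~\ref{le:L2}, $\cH_1(t_n)\to0$ along some sequence $t_n\to+\infty$. Assume that $N\lesssim t^{-\beta}$ for some $\beta\in[\frac12,\kappa)$. This holds for $\beta=\frac12$ by Lemma~\ref{le:H0}. By \eqref{eq:mod}, $|z|\lesssim t^{-\beta-\frac12}$. Integrating \eqref{eq:H2} on $[t,t_n]$ and using \eqref{eq:H1}, we get
\[
\Nin^2\lesssim t^{-2\beta-\alpha}+t^{-\beta-\kappa}.
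\]
By \eqref{eq:H0}, $N^2$ satisfies the same bound. Thus $\beta$ can be replaced by $\min(\beta+\frac\alpha2,\frac{\beta+\kappa}2)$, and we conclude by iteration.\qed

\section{Pairing with free waves}\label{S:4}

Let $\kappa$ be as in Proposition~\ref{pr:as}, $\bW^\infty=\sum_kW_k^\infty$ and $\bI^\infty=f(\bW^\infty)-\sum_kf(W_k^\infty)$.

\begin{lemma}[Exterior region]\label{le:ext}
For $R$ large, $u$ extends uniquely as a solution to $\Sigma_R=\{t\leq R/4,\ t+|x|\geq R\}$, and $\|u-\bW^\infty\|_{\cS(\Sigma_R)}\lesssim R^{-\kappa+\delta}$.
\end{lemma}

\begin{proof}
On $\Sigma_R$, we have $q\lesssim|x|^{-1}\lesssim(R+|t|)^{-1}$. Hence $\|\bW^\infty\|_{\cS(\Sigma_R)}\lesssim R^{-\frac32}$ and $\|\mathbf 1_{\Sigma_R}\bI^\infty\|_{L^1L^2}\lesssim R^{-\frac72}$. Cut off the data of $u-\bW^\infty$ at time $R/4$ to $|x|>R/2$, leaving them unchanged for $|x|>3R/4$. By \eqref{eq:rates}, their energy norm is $O(R^{-\kappa+\delta})$. With these data, we solve
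\[
\Box w=\mathbf 1_{\Sigma_R}\bigl(f(\bW^\infty+w)-f(\bW^\infty)+\bI^\infty\bigr)
\]
by the Strichartz estimate and a contraction argument. The result follows by finite speed of propagation.
\end{proof}

A \emph{test wave} is a smooth complex valued solution of $\Box\psi=0$ on $\RR^6$ with the following properties:
\begin{itemize}
\item $\psi$ and its derivatives are bounded, and $(\psi,\partial_t\psi)(0)\in H^1\times(L^2\cap\dot H^{-1})$;
\item $\psi$ vanishes for $|t|+|x|<1$ and for $|t|-|x|$ large.
\end{itemize}
We set $\psi_R(X)=\psi(X/R)$. For all $t$,
\begin{equation}\label{eq:green}
\|\psi_R(t)\|_{L^2}+\|\partial_t\psi_R(t)\|_{\dot H^{-1}}\lesssim R^{\frac52},\qquad
\frac d{dt}\int(\psi_R\partial_tu-u\partial_t\psi_R)=\int f(u)\psi_R.
\end{equation}
For fixed $R$, the norms of $W_k^\infty$ and $\partial_tW_k^\infty$ in $L^2(\operatorname{supp}\psi_R(t))$ tend to $0$ as $|t|\to\infty$. Using also \eqref{eq:ms}, we obtain
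\begin{equation}\label{eq:zero}
\int_{\RR^6}f(W_k^\infty)\psi_R=0,\qquad \lim_{t\to+\infty}\int(\psi_R\partial_tu-u\partial_t\psi_R)=0.
\end{equation}
Let $\mathfrak m_k=\int f(W_k^\infty)\,dx\neq0$. The first two moments of $f(W_k)-f(W_k^\infty)$ are
\begin{equation}\label{eq:mom}
\begin{aligned}
\mu_k(t)&=\int\bigl(f(W_k)-f(W_k^\infty)\bigr)=\mathfrak m_k\bigl((\lambda_k/\lambda_k^\infty)^{\frac32}-1\bigr),\\
\pi_k(t)&=\int\xi_k\bigl(f(W_k)-f(W_k^\infty)\bigr)=\mu_k\by_k+\mathfrak m_k(\by_k-\by_k^\infty).
\end{aligned}
\end{equation}

\begin{lemma}\label{le:exp}
Let $\psi$ be a test wave and let $R\to+\infty$.

{\rm(i)} Let $\cO=\{t>0\}$. If $\psi$ vanishes for $t+|x|<1$, we also allow $\cO=\RR^6$. Then
\[
\int_\cO\bigl(f(u)-f(\bW^\infty)\bigr)\psi_R=\sum_k\int_0^\infty\bigl(R\mu_k(Rt)\psi+\pi_k(Rt)\cdot\nabla\psi\bigr)(t,\bl_kt)\,dt+O(R^{1-\kappa+\delta}).
\]
If $\psi$ vanishes on all the lines, the error is $o(R^{1-\kappa})$.

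{\rm(ii)} For $\cO=\{t>0\}$ or $\RR^6$, it holds $\int_\cO\bI^\infty\psi_R=R^{-1}\int_\cO S\psi+o(R^{-1})$. If $\cO=\RR^6$ and $\psi$ is even in $X$ and vanishes on all the lines, the error is $o(R^{-2})$.
\end{lemma}

\begin{proof}
(i) The set $\cO\cap\operatorname{supp}\psi_R$ is contained in $\Sigma_R\cup\{t>R/4\}$. By Lemma~\ref{le:ext} and \eqref{eq:green}, $\Sigma_R$ contributes $O(R^{\frac52-2-\kappa+\delta})$. For $t>R/4$, we write
\[
f(u)-f(\bW^\infty)=g+(\bI-\bI^\infty)+\sum_k\bigl(f(W_k)-f(W_k^\infty)\bigr),\qquad |g|\lesssim q^4|\ep|+|\ep|^{\frac73}.
\]
By \eqref{eq:rates}, the term $|\ep|^{7/3}$ contributes $O(R^{\frac72-\frac73\kappa+\delta})=o(R^{1-\kappa})$. Next, we have $\int q_k^4|\ep\psi_R|\,dx\lesssim N\|q_k^3\psi_R\|_{L^2}$. The last norm is $O(1)$. If $\psi$ vanishes on the lines, it is $O(R^{-1/2})$, because then $|\psi_R|\lesssim\min(1,|\xi_k|/R)$. Since $\|\bI-\bI^\infty\|_{L^1}\lesssim t^{-2}|a-a^\infty|$, this term contributes $O(R^{-\kappa+\delta})$.

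Finally, $|f(W_k)-f(W_k^\infty)|\lesssim|a-a^\infty|q_k^7$. For $t\leq CR$, we expand $\psi_R$ to first order at $\xi_k=0$, with remainder $O(\min(|\xi_k|^2/R^2,|\xi_k|/R))$. For $t\geq CR$, we have $q_k\lesssim t^{-1}$ on the support of $\psi_R$. This gives the main term, with an error $O(R^{-\kappa+\delta})$.

(ii) Let $S_R(X)=R^7\bI^\infty(RX)$. Then $S_R\to S$ away from the lines, and $|S_R|\lesssim\sum_{k\neq m}r_k^{-4}r_m^{-3}$. This bound is integrable against $|\psi|$, which gives the first statement.

Moreover, $R(S_R-S)$ converges away from the lines to the odd function
\[
-\sum_k\bigl(f'(\phi)-f'(\phi_k)\bigr)\by_k^\infty\cdot\nabla\phi_k.
\]
On the support of $\psi$, we have $R|S_R-S|\lesssim r_k^{-5}$ near the $k$th line. This follows from the mean value theorem for $r_k\geq C/R$, and from the previous bound otherwise. Elsewhere, $R|S_R-S|\lesssim|X|^{-8}$. If $|\psi|\lesssim r_k$ for all $k$, dominated convergence applies. If $\psi$ is even, the limit is zero.
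\end{proof}

\section{Inelasticity for collinear speeds}\label{S:5}

In this section, $K\geq2$ and the speeds are collinear. Thus the vectors $p_k$ span a plane $P\subset\RR^6$.

\subsection{Separation of the solitons}
Let $\mathcal T_k$ be the set of even test waves that vanish, together with their gradient, on all the lines except the $k$th one.

\begin{lemma}\label{le:sep}
Let $\beta\in\RR$ and $d\in\RR^5$.

{\rm(i)} If $\int_0^\infty(\beta t^{-1}\psi+d\cdot\nabla\psi)(t,\bl_kt)\,dt=0$ for all $\psi\in\mathcal T_k$, then $\beta=0$.

{\rm(ii)} If $\int_0^\infty t^{-2}d\cdot\nabla\psi(t,\bl_kt)\,dt=0$ for all $\psi\in\mathcal T_k$ vanishing on the $k$th line, then $d=0$.
\end{lemma}

\begin{proof}
\emph{Construction of test waves.} Let $e_m\in P$ be a unit vector orthogonal to $p_m$. Let $\zeta\neq0$ be a complex null vector orthogonal to $P$. The linear maps
\[
\cR_mX=\langle e_m,X\rangle\zeta-\langle\zeta,X\rangle e_m
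\]
belong to the complexified Lorentz algebra. They commute, and they satisfy $\cR_mp_m=0$ and $\cR_m^3=0$. We use the same letters for the associated vector fields. For any smooth $\psi$, the function $\cR_m\psi$ vanishes on the $m$th line, where its differential is $d\psi\circ\cR_m$. Hence $\cR_m^3\psi$ vanishes there to second order. Set $\mathcal P=\prod_{m\neq k}\cR_m^3$.

Let $E_\pm$ be the forward and backward fundamental solutions of $\Box$. Let $h$ be smooth, odd and compactly supported in $\{|x|>|t|+1\}$. By the Huygens principle, $\psi=(E_+-E_-)*h$ is an even test wave. The formula for radial waves in $\RR^5$ gives
\[
\int_0^\infty\tau^{-j}\psi(\tau p_k)\,d\tau=\int_{\RR^6}hU_j,\qquad
U_j=-\frac1{8\pi^2r_k}\,\partial_{r_k}\Bigl(\frac{(\tau_k+r_k)^{-j}}{r_k}\Bigr).
\]
Replacing $h$ by $\mathcal Ph$ gives $\mathcal P\psi\in\mathcal T_k$. Replacing it by $\cR_k\mathcal Ph$ gives an element of $\mathcal T_k$ that also vanishes on the $k$th line. Thus the assumptions in (i) and (ii) imply, respectively,
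\begin{equation}\label{eq:PU}
\mathcal P\bigl(\beta U_1^{\rm odd}-\gamma_kd\cdot\nabla U_0\bigr)=0,\qquad \mathcal P\cR_k\bigl(d\cdot\nabla U_2^{\rm even}\bigr)=0
\end{equation}
for $|x|>|t|+1$. Here odd and even parts are taken with respect to $X\mapsto-X$.

\emph{Orders of the singularities.} We say that a function has order $j$ if it equals $r_k^{-j}$ times a rational function with neither a zero nor a pole along the irreducible complex quadric $r_k^2=0$. The functions $U_1^{\rm odd}$ and $U_2^{\rm even}$ are obtained by replacing $(\tau_k+r_k)^{-j}$ with $\frac12((\tau_k+r_k)^{-j}+(\tau_k-r_k)^{-j})$. Hence they have order $3$, as does $U_0$. Their derivatives in any direction not parallel to $p_k$ have order $5$. For $m\neq k$,
\[
\cR_m(r_k^2)=2\langle e_m,p_k\rangle\,\tau_k\langle\zeta,X\rangle
\]
is not divisible by $r_k^2$. So $\cR_m$ raises any positive order by $2$, and $\mathcal P$ annihilates no function of positive order.

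The first identity in \eqref{eq:PU} thus gives $d=0$, and then $\beta=0$. Since $\cR_k$ annihilates $\tau_k$ and $r_k$, the function $\cR_k(d\cdot\nabla U_2^{\rm even})$ is, up to sign, the derivative of $U_2^{\rm even}$ in the direction $\cR_k(0,d)$. This direction is orthogonal to $p_k$. The second identity therefore gives $\cR_k(0,d)=0$ for every $\zeta$. Then $(0,d)$ is parallel to $p_k$, and so $d=0$.
\end{proof}

\subsection{Equilibria of collinear charges}

\begin{lemma}\label{le:eq}
Let $(x_m)$ be a finite, nonempty family of distinct real numbers. Let $c_m'\neq0$ be real numbers such that, for every $k$,
\[
\sum_{m\neq k}c_m'\frac{x_k-x_m}{|x_k-x_m|^5}=0.
\]
Then $\sum_mc_m'\neq0$.
\end{lemma}

\begin{proof}
On the half-plane $y>0$, let $U=\sum_mc_m'((x-x_m)^2+y^2)^{-3/2}$. It satisfies $\Delta U+\frac3yU_y=0$. Hence there is a function $H$ such that
\[
H_x=-2y^3U_xU_y,\qquad H_y=y^3(U_x^2-U_y^2).
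\]
This is an analogue of the primitive of $\operatorname{Im}(f^2dz)$ used by Smirnov \cite{Sm}. We compute $\Delta H=3y^2|\nabla U|^2=\frac3y|\nabla H|$. Thus $H$ satisfies the strong maximum principle. It is not constant, so it has no interior minimum.

Away from the points $x_k$, $H$ extends continuously to the axis $y=0$, where it is locally constant. Let $r$ be the distance to $(x_k,0)$. By assumption, $\nabla(U-c_k'r^{-3})=O(r)$ near this point. Therefore $H-\frac94(c_k')^2y^4r^{-8}$ has bounded gradient there. It follows that $H$ takes the same value on both sides of $x_k$. We normalize $H=0$ on the axis. Then $\liminf H\geq0$ at each point $x_k$.

Assume that $\sum_mc_m'=0$. At infinity, the leading term of $U$ is then $\tilde U=C\partial_x^j(x^2+y^2)^{-3/2}$, with $j\geq1$ and $C\neq0$. So $H\to0$ at infinity. Its leading term $\tilde H$ is homogeneous of degree $-4-2j$, and by Euler's identity,
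\[
-(4+2j)\tilde H=y^4(\tilde U_x^2-\tilde U_y^2)-2xy^3\tilde U_x\tilde U_y.
\]
By Rolle's theorem, $\tilde U_y=-3Cy\,\partial_x^j(x^2+y^2)^{-5/2}$ vanishes at some point of the line $y=1$. At this point $\tilde U_x\neq0$. Otherwise $\tilde U$ would also vanish there, by homogeneity, and the second order equation for its angular part would give $\tilde U\equiv0$. Thus $\tilde H<0$ at this point. Consequently $H$ takes negative values and has an interior minimum, a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{th:1} for collinear speeds}
Assume that $u$ is global and is also a multi-soliton at $-\infty$. Then $\check u(X)=u(-X)$ is a multi-soliton at $+\infty$. We mark the objects associated with it by a check.

\emph{Step 1: matching of the parameters.} Let $\mathcal K=\{|t|\leq\frac14,\ 2\leq|x|\leq3\}$. Applying Lemma~\ref{le:ext} to $u$ and $\check u$ and rescaling, we get
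\begin{equation}\label{eq:match}
\bigl\|R^3\bW^\infty(RX)-R^3\check\bW^\infty(-RX)\bigr\|_{\cS(\mathcal K)}\lesssim R^{\frac32-\kappa+\delta}.
\end{equation}
On $\mathcal K$, we have $R^3\bW^\infty(RX)=\phi-R^{-1}\sum_k\by_k^\infty\cdot\nabla\phi_k+O(R^{-2})$. Taking $\kappa=2$, we obtain $\phi=\check\phi$ on $\mathcal K$, and then everywhere by analyticity. Comparing singularities, we see that $u$ and $\check u$ have the same parameters $(p_k,c_k)$, up to relabeling.

\emph{Step 2: the configuration is balanced.} Let $\psi$ be an even test wave. By \eqref{eq:green} and \eqref{eq:zero},
\begin{equation}\label{eq:two}
0=\int_{\RR^6}f(u)\psi_R=\int_{t>0}\bigl(f(u)+f(\check u)\bigr)\psi_R.
\end{equation}
By \eqref{eq:zero}, the integral $\int_{t>0}(f(W_m^\infty)+f(\check W_m^\infty))\psi_R$ vanishes if $\check\by_m^\infty=-\by_m^\infty$. In general, the Taylor expansion used in Lemma~\ref{le:exp} shows that it converges to
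\[
\mathfrak m_m(\by_m^\infty+\check\by_m^\infty)\cdot\int_0^\infty\nabla\psi(t,\bl_mt)\,dt.
\]
Now take $\psi\in\mathcal T_k$ and let $R\to\infty$ in \eqref{eq:two}. The coefficient in \eqref{eq:la} is the same for $u$ and $\check u$. Hence Lemma~\ref{le:exp} and \eqref{eq:mom} give
\[
\int_0^\infty\Bigl(\frac{3\beta_k\Phi_k(p_k)}{\lambda_k^\infty t}\,\psi+(\by_k^\infty+\check\by_k^\infty)\cdot\nabla\psi\Bigr)(t,\bl_kt)\,dt=0.
\]
By Lemma~\ref{le:sep}(i), $\Phi_k(p_k)=0$ for all $k$. We may therefore take $\kappa=3$. Then \eqref{eq:match} gives $\sum_m(\by_m^\infty+\check\by_m^\infty)\cdot\nabla\phi_m=0$, and so $\check\by_m^\infty=-\by_m^\infty$ for all $m$.

\emph{Step 3: the forces vanish.} Fix $k$ and translate $u$ in space so that $\by_k^\infty=\check\by_k^\infty=0$. By \eqref{eq:y} and \eqref{eq:mom}, both $\pi_k$ and $\check\pi_k$ equal $t^{-2}d+o(t^{-2})$, with $d=\mathfrak m_k\mathsf B_k\nabla\Phi_k(p_k)$. Let $\psi\in\mathcal T_k$ vanish on the $k$th line. By \eqref{eq:two}, \eqref{eq:zero} and Lemma~\ref{le:exp},
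\[
0=R^{-1}\int_{\RR^6}S\psi+2R^{-2}\int_0^\infty t^{-2}d\cdot\nabla\psi(t,\bl_kt)\,dt+o(R^{-2}).
\]
Both coefficients must vanish. By Lemma~\ref{le:sep}(ii), $\nabla\Phi_k(p_k)=0$. By homogeneity, $\partial_t\Phi_k(p_k)=0$ as well.

\emph{Step 4: contradiction.} Parametrize the future unit hyperbola of $P$ by arc length $\vartheta$. We may assume that $p_k$ corresponds to $\vartheta_k$, with $\vartheta_1<\dots<\vartheta_K$. On this curve, $r_m=|\sinh(\vartheta-\vartheta_m)|$. For $\vartheta>\vartheta_1$ and $m\geq2$, set
\[
x=\coth(\vartheta-\vartheta_1),\quad x_m=\coth(\vartheta_m-\vartheta_1),\quad c_m'=c_m\sinh^{-3}(\vartheta_m-\vartheta_1).
\]
For $k\geq2$, we have
\[
\sinh^3(\vartheta-\vartheta_1)\,\Phi_k=c_1+\sum_{m\neq1,k}c_m'|x-x_m|^{-3}.
\]
By Steps 2 and 3, this function vanishes to second order at $x_k$. So the family $(x_m,c_m')_{m\geq2}$ satisfies the assumption of Lemma~\ref{le:eq}. But $\sum_{m\geq2}c_m'=\Phi_1(p_1)=0$, a contradiction.\qed

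\section{Dispersion for non-collinear speeds}\label{S:6}

We prove Theorem~\ref{th:2}. This also completes the proof of Theorem~\ref{th:1}, since for a multi-soliton at $-\infty$ the norm in Theorem~\ref{th:2} tends to $0$.

The Sylvester--Gallai theorem \cite{AZ} states that if a finite subset of a real affine space is not contained in a line, then some line contains exactly two of its points. After relabeling, we may thus assume that
\begin{equation}\label{eq:SG}
p_m\notin\operatorname{span}(p_1,p_2)\quad\text{for all }m\geq3.
\end{equation}
The local notation of Sections~\ref{S:3} and~\ref{S:5} is no longer in force.

\subsection{Reduction to integrals on null hyperplanes}
For $b\in\CC^4$, define the null vector $n(b)$ by
\[
\langle n(b),X\rangle=v_b(X):=t+x_5-2\sum_{i=1}^4b_ix_i+(t-x_5)\sum_{i=1}^4b_i^2.
\]
Let $\omega_k(b)=v_b(p_k)$, which is positive for real $b$. Let $\partial=\frac12(\partial_{b_1}-i\partial_{b_2})$; we also denote this derivative by a prime. We call \emph{pencil} a complex line of $\CC^4$ directed by $\partial$. Since $\partial^2v_b=0$, the functions $\omega_k$ are affine on each pencil. On a generic pencil they have distinct zeros.

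For real $b$, we set
\[
\mathcal G(b)=\int_{\mathbb S^5}(v_b)_+S,\qquad Q(b)=\partial^2\mathcal G(b)=\int_{\mathbb S^5}\delta_0(v_b)\,(v_b')^2f(\phi),
\]
where $\delta_0$ is the Dirac mass. The terms $f(\phi_k)$ of $S$ do not contribute to $Q$. Indeed, they are invariant under the rotations fixing $p_k$ and $n(b)$, while $(v_b')^2$ is a harmonic polynomial on $n(b)^\perp/n(b)$.

For $v>0$, we introduce the operators $D_k=v(\omega_k\partial+\omega_k'v\partial_v)$. They commute, and $D_k$ annihilates all functions of $\omega_k/v$. Let $\cD=D_1\cdots D_K$. For any function $\mathcal G$ of $b$,
\[
\cD(v^{-1}\mathcal G)=v^{K-1}\cD_0\mathcal G,
\]
where $\cD_0=\omega_1\cdots\omega_K\partial^K+\cdots$ is an operator in $\partial$ with polynomial coefficients. On a generic pencil, the kernel of $\cD_0$ contains the functions $\omega_k$. It also contains $\sum_k\alpha_k\omega_k\log\omega_k$ whenever the constants $\alpha_k$ satisfy $\sum_k\alpha_k\omega_k=0$. These functions span a space of dimension $K$, which is therefore the whole kernel. Hence $\cD_0=\cD_1\partial^2$, and
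\begin{equation}\label{eq:rat}
\text{on a generic pencil, every function annihilated by $\cD_1$ is rational.}
\end{equation}

\begin{proposition}\label{pr:Q}
Under \eqref{eq:SG}, the distribution $\cD_1Q$ is not zero on $\RR^4$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{th:2}, assuming Proposition~\ref{pr:Q}]
Choose $h_2\in\cC_c^\infty(\RR^4)$ with $\int h_2\cD_1Q\neq0$. Choose $h_1\in\cC_c^\infty((v_0,\infty))$, with $v_0$ large, such that
\[
\int v^{K-1}h_1=1,\qquad \int v^{K+1}h_1=\int v^{K+2}h_1=0.
\]
Let ${}^t\cD$ be the transpose of $\cD$, and set
\[
h=v\cdot{}^t\cD(h_1h_2),\qquad \psi(X)=\int_{\RR^4}h(v_b(X),b)\,db.
\]
We have $\int h\,dv=\int vh\,dv=0$, so the Fourier transform of $h$ in $v$ vanishes to second order at $0$. By Plancherel's theorem in polar coordinates, $(\psi,\partial_t\psi)(0)\in H^1\times(L^2\cap\dot H^{-1})$. Thus $\psi$ is a test wave, and it vanishes for $t+|x|<1$.

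For any smooth function $\Theta$,
\[
\int_0^\infty\psi(\tau p_k)\Theta(\tau)\,d\tau=\iint h_1h_2\,\cD\Bigl(\frac v{\omega_k}\Theta\Bigl(\frac v{\omega_k}\Bigr)\Bigr)=0.
\]
Hence $\psi$ vanishes on all the lines. In the same way, using $\partial^2v_b=0$ and the homogeneity of $S$,
\[
\int_0^\infty\nabla\psi(\tau p_k)\frac{d\tau}\tau=\iint hv^{-2}\,\nabla_xv_b=0,\qquad
\int S\psi=\iint hv^{-2}\mathcal G=\int h_2\cD_1Q\neq0.
\]
By \eqref{eq:la} and \eqref{eq:mom}, $t\pi_k(t)$ converges as $t\to+\infty$. So Lemma~\ref{le:exp} with $\kappa=2$ and \eqref{eq:zero} give
\[
\int_{\RR^6}f(u)\psi_R=R^{-1}\int S\psi+o(R^{-1}).
\]
For $t<0$, $\psi_R(t)$ is supported in $|x|\geq|t|+R$. The extension operator from the exterior of a ball to $\dot H^1(\RR^5)$ has a norm independent of the radius. By \eqref{eq:green} and \eqref{eq:zero}, we conclude that for all large $R$,
\[
R^{-1}\lesssim\Bigl|\int_{\RR^6}f(u)\psi_R\Bigr|\lesssim R^{\frac52}\liminf_{t\to-\infty}\|\nabla_{t,x}u(t)\|_{L^2(|x|>|t|+R)}.\qedhere
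\]
\end{proof}

\subsection{Analytic continuation}
Let $\cX$ be the variety of points $(X,r_1,\dots,r_K,w)$ of $\CC^6\times(\CC^*)^K\times\CC$ such that
\[
r_k^2=\langle X,X\rangle+\langle p_k,X\rangle^2,\qquad w^3=\sum_kc_kr_k^{-3},
\]
modulo the scalings $(X,r,w)\mapsto(\mu X,\mu r,w/\mu)$, $\mu\in\CC^*$. Let $\cX_b=\cX\cap\{v_b=0\}$. Let $\varpi_b$ be the contraction of the form $dX/dv_b$ with the Euler vector field. On $\cX_b$, we consider the regular $4$-forms
\[
\Omega=w^7(v_b')^2\varpi_b,\qquad \Omega^0=r_1^{-4}r_2^{-3}(v_b')^2\varpi_b.
\]
For real $b$, the points with $X$ and $w$ real and $r_k>0$ form a topological sphere $\Gamma_b\subset\cX_b$, even if $\phi$ changes sign. On this sphere $w^7=f(\phi)$, so that $Q(b)=\int_{\Gamma_b}\Omega$.

Any morphism of complex algebraic varieties is a locally trivial topological fibration over a dense Zariski open subset of its target \cite[Corollaire 5.1]{Ve}. So the groups $H_4(\cX_b,\ZZ)$ form a local system on a dense Zariski open set $\mathcal U\subset\CC^4$. The \emph{periods} of $\Omega$ and $\Omega^0$, that is, their integrals over locally constant classes, are holomorphic in $b$; see \cite{Ph,Va}. (The singular points of $\cX_b$, if any, lie in $\{w=0\}$. In that case one passes to homology relative to this set and to a resolution.)

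Let $\mathcal V$ be the local system generated over $\ZZ$ by all continuations of $\Gamma_b$, starting from a small real ball in $\mathcal U$. We study it near the hypersurface $\{\omega_1=0\}$. Through $b\mapsto n(b)$, this hypersurface is an open subset of the projectivization of the cone
\[
\cC=\{n\in\CC^6:\langle n,n\rangle=\langle n,p_1\rangle=0\}.
\]
On $\cC$, we view $\omega_m=\langle n,p_m\rangle$ as a linear form. For $m\geq2$, let
\[
g_m=-\langle p_1,p_m\rangle>1,\qquad s_m^\pm=-\frac{g_m\pm1}{\omega_m}.
\]
The vectors $(p_m-g_mp_1)/(g_m\pm1)$ are pairwise distinct, because the length of such a vector determines the sign and $g_m$. Hence the numbers $s_m^\pm$ are distinct at a generic point of $\cC$.

By a \emph{path} $C$, we mean a path on the Riemann sphere which meets $\{0,\infty\}\cup\{s_m^\pm:m\geq2\}$ exactly at its two ends, together with a determination along $C$ of the square roots in
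\[
J_m(C)=\fp\int_Cs^{-\frac12}\bigl((g_m+\omega_ms)^2-1\bigr)^{-\frac32}ds,\qquad m\geq2.
\]
Here f.p.\ denotes Hadamard's finite part.

\begin{lemma}[Local monodromy]\label{le:loc}
Let $b^0$ be a generic point of $\{\omega_1=0\}$. Use $z=2\omega_1$ as a coordinate on the pencil through $b^0$. Let $\Gamma$ be a locally constant class for small $z\neq0$, and let $\var\Gamma$ be its increment after one turn around $z=0$. Then there are finitely many paths $C_\nu$, integers $N_\nu$ and cube roots of unity $\jmath_\nu$ such that, as $z\to0$ along a ray,
\begin{align*}
\int_{\var\Gamma}\Omega&=2i\pi^2(\omega_1')^2z^{-\frac12}\cdot\frac73|c_1|^{\frac43}\sum_\nu N_\nu\jmath_\nu\sum_{m\geq2}c_mJ_m(C_\nu)+\cdots,\\
\int_{\var\Gamma}\Omega^0&=2i\pi^2(\omega_1')^2z^{-\frac12}\sum_\nu N_\nu J_2(C_\nu)+\cdots.
\end{align*}
The dots stand for a linear combination of $z^{-2}$ and $z^{-1}$, plus $o(|z|^{-1/2})$.
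\end{lemma}

\begin{proof}
\emph{Step 1: coordinates.} Let $n_0=n(b^0)$ and $n_1=n'(b^0)$. We may assume that $\omega_1'=\langle n_1,p_1\rangle\neq0$. The quadratic form $r_1^2$ has kernel $\CC p_1$, and its restriction to $\{n_0,n_1\}^\perp$ has kernel $\CC n_0$. Let $y\in\CC^3$ be $r_1^2$-orthonormal coordinates on a complement of $n_0$ in $\{n_0,n_1\}^\perp$. Choose a vector $n_2$ that is $r_1^2$-isotropic and $r_1^2$-orthogonal to this complement, with $\langle n_0,n_2\rangle=1$ and $\langle n_1,n_2\rangle=0$. The hyperplanes of the pencil are then parametrized by
\[
X=\tau(p_1-\omega_1n_2)-sn_0+y,\qquad\text{with}\quad r_1^2=y^2+z\tau s,\quad v_b'=\omega_1'\tau.
\]
Computing a Gram determinant, we find $(v_b')^2\varpi_b=\pm i(\omega_1')^2ds\,dy$ in the chart $\tau=1$. Let $\Lambda$ be the projective line $\{y=0\}$ at $z=0$. On $\Lambda$, in this chart, $r_m^2=(g_m+\omega_ms)^2-1$. This has simple zeros at $s_m^\pm$, and $r_m\neq0$ at the points $0$ and $\infty$ of $\Lambda$.

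\emph{Step 2: localization near $\Lambda$.} Choose an algebraic Whitney stratification of $\mathbb P^5$ such that the quadrics $r_k^2=0$ are unions of strata and the number of preimages in $\cX$ is constant on each stratum. An isotopy that preserves the strata then lifts to $\cX$, by continuity of the roots $r_k$ and $w$.

We claim that, for generic $n_0$, the hyperplane $n_0^\perp$ is transverse to all strata outside $\Lambda$. Let $\Sigma$ be the cone over a stratum. Consider the pairs $(X,n)\in\Sigma\times\cC$ with $T_X\Sigma\subset n^\perp$. They form a finite union of manifolds. By Sard's theorem, each of these projects submersively to $\cC$ above a generic $n_0$. On these manifolds $\langle n,X\rangle=0$ and $\langle n,dX\rangle=0$, so that $\langle dn,X\rangle=0$. Thus $X$ is orthogonal to $T_{n_0}\cC$. This means that $X\in\operatorname{span}(n_0,p_1)$, which proves the claim.

Let $\mathcal N_z\subset\cX_b$ be the preimage of the tube $|y|^2\leq\varsigma^2(|\tau|^2+|s|^2)$. For small generic $\varsigma$, the boundary of the tube is transverse to the strata at $z=0$. Thom's first isotopy lemma \cite{GM} states that a proper map which is a submersion on each stratum of a Whitney stratification is locally trivial, compatibly with the strata. Hence the closures of $\cX_b\setminus\mathcal N_z$, with their boundaries, form a trivial family over a whole disc centered at $z=0$. By excision, the image of $\var\Gamma$ in $H_4(\cX_b,\mathcal N_z)$ is zero. So $\var\Gamma$ is represented by a cycle in $\mathcal N_z$.

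\emph{Step 3: shape of the cycle.} Fix small disjoint discs in $\Lambda$ around $0$, $\infty$ and the points $s_m^\pm$. Then fix $\varsigma$ small, and then $z=z_0$ small. We project $\mathcal N_z$ to $\Lambda$ by $[\tau:s]$. Away from the discs centered at the points $s_m^\pm$, we have $|r_1^3\Phi_1|<\frac12|c_1|$. On each sheet there is then a cube root of unity $\jmath$ such that
\begin{equation}\label{eq:w7}
w^7=\jmath\,c_1^{\frac73}r_1^{-7}\Bigl(1+\frac{r_1^3\Phi_1}{c_1}\Bigr)^{\frac73}=\jmath\Bigl(c_1^{\frac73}r_1^{-7}+\frac73|c_1|^{\frac43}r_1^{-4}\Phi_1+O(r_1^{-1})\Bigr).
\end{equation}
Away from all the discs, normalize $\tau s=1$ locally and write $(r_1,y)=z^{\frac12}(\mathsf r,\mathsf y)$. This part of $\mathcal N_z$ is a fiber bundle over a finite covering of the complement of the discs. Its fiber is a large ball in
\[
\mathsf F=\{(\mathsf r,\mathsf y)\in\CC^*\times\CC^3:\mathsf r^2=\mathsf y^2+1\},
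\]
and it has the homotopy type of $\mathsf F$. The space $\mathsf F$ retracts onto $\{|\mathsf r|=1,\ \mathsf y\in(\mathsf r^2-1)^{1/2}\mathbb S^2\}$, which consists of two $3$-spheres meeting at two points. Thus $H_2(\mathsf F)=H_4(\mathsf F)=0$, and these two spheres generate $H_3(\mathsf F)$. On each of them,
\begin{equation}\label{eq:per}
\int\mathsf r^{-4}d\mathsf y=\pm4\pi\int_{\text{half circle}}\mathsf r^{-3}(\mathsf r^2-1)^{\frac12}d\mathsf r=\pm2\pi^2.
\end{equation}
By the Leray spectral sequence, the fourth homology of the bundle relative to its part over the boundary circles is generated by products (arc)$\times$($3$-cycle of $\mathsf F$). Hence $\var\Gamma$ is represented by a sum of such products and of chains lying over the discs. We call these chains \emph{caps}.

Over the disc centered at $s_m^\pm$, keep $\tau s=1$. Replace the coordinate $s$ by
\[
\varrho=\Phi_1^{-1/3}=c_m^{-1/3}r_m\bigl(1+O(r_m^3)\bigr).
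\]
Then
\[
r_1^2=y^2+z,\qquad w^3=c_1r_1^{-3}+\varrho^{-3},\qquad \Omega=w^7H(\varrho,y,z)\,\varrho\,d\varrho\,dy.
\]
The function $H$ is holomorphic. It has no linear term in $\varrho$, because $s$ is a holomorphic function of $(r_m^2,y,z)$. We move the ends of the products slightly, so that each of them lies in a set $\{\varrho=\varrho_0\}$.

We now transport the cycle to $z=\mu^2z_0$, for $0<\mu\leq1$. We multiply $(r_1,y)$ by $\mu$ everywhere. In the caps at $s_m^\pm$, we also multiply $\varrho$ by $\mu$. We close up the cycle by extending the arcs along the \emph{necks} $\varrho\in[\mu\varrho_0,\varrho_0]$.

\emph{Step 4: expansion in $\mu$.} The group $SO(3)$ acts on $y$ and is connected. Hence integration over a $3$-cycle of $\mathsf F$, or over a cap at $s_m^\pm$, is invariant under this action. In particular, the terms of odd degree in $y$ in the Taylor expansions below do not contribute.

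A cap at $s_m^\pm$ contributes $\mu^{-2}\int w^7H(\mu\varrho,\mu y,\mu^2z_0)\varrho\,d\varrho\,dy=C\mu^{-2}+O(1)$.

On a neck, we expand $H$ and \eqref{eq:w7} in convergent series. The general term is $r_1^{3j-7}\varrho^{1+l-3j}y^\beta z^e$, with $l\neq1$ and $|\beta|$ even. It contributes a multiple of
\[
\mu^{3j-4+|\beta|+2e}\int_{\mu\varrho_0}^{\varrho_0}\varrho^{1+l-3j}d\varrho.
\]
The lower limit gives the power $\mu^{l-2+|\beta|+2e}$, which is never $\mu^{-1}$. Logarithms occur only for $l\geq4$. The upper limit never gives $\mu^{-3}$, and it gives $\mu^{-1}$ exactly for $j=1$, $\beta=0$, $e=0$. The sum of these last terms is the finite part of the integral of the second term of \eqref{eq:w7}, with $\Phi_1$ evaluated on $\Lambda$.

On the rest of the cycle we use \eqref{eq:w7}. The first term gives $C\mu^{-4}+C'\mu^{-2}+O(1)$, and the remainder gives $O(\mu^2)$. The second term gives $\mu^{-1}$ times its integral with $\Phi_1$ evaluated on $\Lambda$, up to $O(1)$. In this integral, we shrink the cap at $0$ by $(r_1,y,s)\mapsto(\mu'r_1,\mu'y,\mu'^2s)$ and extend the arcs accordingly. The cap then contributes $O(\mu')$, and we let $\mu'\to0$. We treat the cap at $\infty$ in the same way, in the chart $s=1$.

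By \eqref{eq:per}, integrating $r_1^{-4}dy$ over a $3$-cycle of the fiber gives $2\pi^2N_\nu(zs)^{-1/2}$ in the chart $\tau=1$, with $N_\nu\in\ZZ$. This proves the first formula. The second follows from the same computation on the same cycle. Indeed, near $s_m^\pm$, the function $r_1^{-4}r_2^{-3}$ equals $r_1^{-4}\varrho^{-3}$ times a holomorphic function with no linear term in $\varrho$.
\end{proof}

\subsection{The two-soliton integral}
The form $x^{-1/2}((x+g_m)^2-1)^{-3/2}dx$ is an odd meromorphic differential without residues on an elliptic curve. The finite part of its integral between two branch points is half of a period. We denote by $\mathbb L_m$ the group of half periods. For $g=g_2$, we have $\mathbb L_2=\ZZ\Pi_1+i\ZZ\Pi_2$, where
\[
\Pi_1=\int_0^\infty\frac{x^{-\frac12}\,dx}{((g+x)^2-1)^{\frac32}}>0,\qquad \Pi_2=\fp\int_0^{g-1}\frac{x^{-\frac12}\,dx}{((g-x)^2-1)^{\frac32}}<0.
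\]
To see the sign of $\Pi_2$, expand $(g+1-x)^{-3/2}$ in powers of $x$. The Beta function $B(j+\frac12,-\frac12)$ is zero for $j=0$ and negative for $j\geq1$.

\begin{lemma}\label{le:mod}
Near a generic point of $\{\omega_1=0\}$, there are two sections of $\mathcal V$ for which the sum $\sum_\nu N_\nu J_2(C_\nu)$ of Lemma~\ref{le:loc} equals, respectively,
\[
\pm8\,\Pi_1\omega_2^{-\frac12}\quad\text{and}\quad\pm8i\,\Pi_2\omega_2^{-\frac12}.
\]
\end{lemma}

\begin{proof}
\emph{Explicit formula.} For real $b$, we have $\int_{\Gamma_b}\Omega^0=\partial^2\mathcal G^0$, where $\mathcal G^0=\int_{\mathbb S^5}(v_b)_+r_1^{-4}r_2^{-3}$. We use the identities
\[
r_1^{-4}r_2^{-3}=\frac{15}4\int_0^\infty\frac{x\,dx}{(xr_1^2+r_2^2)^{\frac72}},\qquad
\int_{\mathbb S^5}v_+\mathsf q^{-\frac72}=\frac{8\pi^2}{15}\Bigl(\frac{\mathsf q^{-1}(v)}{\det\mathsf q}\Bigr)^{\frac12}.
\]
The second one holds for any linear form $v$ and any positive definite quadratic form $\mathsf q$. For $\mathsf q=xr_1^2+r_2^2$, we compute
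\[
\det\mathsf q=x(1+x)^4(g^2-1),\qquad \mathsf q^{-1}(v_b)=\frac{x^2\omega_1^2+2gx\omega_1\omega_2+\omega_2^2}{x(1+x)(g^2-1)}.
\]
With $\zeta=\omega_1/\omega_2$ and $\mathsf P(x)=x^2+2gx+1$, this gives
\[
\mathcal G^0=\frac{2\pi^2\omega_2}{g^2-1}\,T(\zeta),\qquad T(\zeta)=\zeta^{\frac32}\int_0^\infty(x+\zeta)^{-\frac52}\mathsf P(x)^{\frac12}dx.
\]

\emph{Monodromy.} Let $-\zeta_0$ and $-1/\zeta_0$ be the roots of $\mathsf P$, with $0<\zeta_0<1$. The function $T$ continues along all paths in $\CC\setminus\{0,\zeta_0,1/\zeta_0\}$. Shrinking $\mathcal U$, we may assume that $\zeta$ maps $\mathcal U$ into this set. The induced map on fundamental groups is onto, since $\zeta$ is a M\"obius function on a generic pencil. Hence every integer combination of branches of $T$ arises from a section of $\mathcal V$. Set
\[
T_1=\zeta^{\frac32}\,\fp\int_0^\infty x^{-\frac52}\mathsf P(x-\zeta)^{\frac12}dx,\qquad
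T_2=\zeta^{\frac32}\,\fp\int_0^{\zeta_0-\zeta}x^{-\frac52}\mathsf P(-x-\zeta)^{\frac12}dx.
\]
The functions $T-T_1$ and $\zeta^{-3/2}T_j$ are holomorphic at $0$. We denote by $\theta_j\in\RR$ the value of $\zeta^{-3/2}T_j$ at $0$. The increment of $T$ around $0$ is $-2T_1$. When $\zeta$ turns around $\zeta_0$, the branch point $x=\zeta-\zeta_0$ turns around the end of the contour, so the increment of $T_1$ is $\pm2iT_2$.

We take the sections corresponding to $4iT_2$ and $2T_1$. Their increments around $0$ correspond to $-8iT_2$ and $-4T_1$. Applying $\partial^2$ and comparing with Lemma~\ref{le:loc}, we find that $\omega_2^{1/2}\sum_\nu N_\nu J_2(C_\nu)$ equals, respectively,
\[
\pm\frac{6\sqrt2\,\theta_2}{g^2-1}\quad\text{and}\quad\pm i\,\frac{3\sqrt2\,\theta_1}{g^2-1}.
\]

\emph{Identification of the constants.} These two numbers depend only on $g$. To compute them, we may take $K=2$ and let $g>1$ vary. In that case $\omega_2^{1/2}J_2(C)\in\mathbb L_2$ for every path $C$. So the two numbers are integer multiples of $\Pi_1$ and of $i\Pi_2$, respectively. By continuity, the integers do not depend on $g$. As $g\to1$,
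\[
\theta_2\to\frac43,\qquad\theta_1\sim-\pi(g-1),\qquad\Pi_1\sim\frac1{\sqrt2\,(g-1)},\qquad\Pi_2\to-\frac{3\pi}{8\sqrt2}.
\]
Both integers are therefore $\pm8$.
\end{proof}

\subsection{Proof of Proposition~\ref{pr:Q}}
Assume that $\cD_1Q=0$. By analytic continuation, $\cD_1$ annihilates the period of $\Omega$ over every section of $\mathcal V$. By \eqref{eq:rat}, these periods are single valued on a generic pencil. Hence $\int_{\var\Gamma}\Omega=0$ for each of the two sections of Lemma~\ref{le:mod}. By Lemma~\ref{le:loc}, for $\Pi=\Pi_1$ and for $\Pi=i\Pi_2$, there are data $(C_\nu,N_\nu,\jmath_\nu)$ such that
\begin{equation}\label{eq:rel}
\sum_\nu N_\nu\jmath_\nu\sum_{m\geq2}c_mJ_m(C_\nu)=0,\qquad\sum_\nu N_\nu J_2(C_\nu)=\pm8\,\Pi\,\omega_2^{-\frac12}.
\end{equation}
This holds at almost every point of a small ball of $\{\omega_1=0\}$. Up to homotopy of the paths, there are only countably many possible data. So one choice works on a set of positive measure. The terms of \eqref{eq:rel} are holomorphic and homogeneous of degree $-\frac12$ in $n$. Thus, for this choice, \eqref{eq:rel} holds on an open subset of $\cC$.

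\emph{Elimination of the solitons $m\geq3$.} Consider the linear forms $u_m^\pm=1/s_m^\pm$ on $\cC$ and their nonzero differences, up to proportionality. The functions $J_m(C)$ continue analytically away from the zero sets of these forms. These zero sets are distinct irreducible hyperplane sections of $\cC$. So for each form $\mathsf h$ there is a loop along which $\mathsf h^{1/2}$ changes sign while the square roots of the other forms do not. Let $\mathsf M_{\mathsf h}$ denote continuation along this loop. Set
\[
\mathsf M=\prod_{\mathsf h}(1+\mathsf M_{\mathsf h}),
\]
where the product is taken, in any order, over the forms not proportional to $\omega_2$. By \eqref{eq:SG}, $\mathsf M\omega_m^{-1/2}=0$ for $m\geq3$. On the other hand, $\mathsf M$ multiplies $\omega_2^{-1/2}$ by a power of $2$. We claim that, for every path $C$,
\begin{equation}\label{eq:claim}
\mathsf MJ_m(C)\in\CC\,\omega_m^{-\frac12}\quad(m\geq3),\qquad\mathsf MJ_2(C)\in\mathbb L_2\,\omega_2^{-\frac12}.
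\end{equation}
By additivity, we may assume that $C$ starts at $0$. If it ends at $0$, at $\infty$, or at $s_l^\pm$ with $\omega_l$ proportional to $\omega_m$, the claim follows from the change of variable $x=\omega_ms$. For $m=2$, we use here that $l=2$ by \eqref{eq:SG}.

Otherwise, $C$ ends at $1/u_l^\pm$, and the three forms $u_l^\pm$, $u_l^\pm-u_m^+$ and $u_l^\pm-u_m^-$ are pairwise non-proportional. Along any loop, $J_m(C)$ is changed into $\pm J_m(C)$ modulo $\mathbb L_m\omega_m^{-1/2}$. The sign is that acquired by the integrand at the end point, that is, by the square root of the product of these three forms. At least one of them is not proportional to $\omega_2$. The corresponding factor of $\mathsf M$ annihilates $J_m(C)$ modulo $\mathbb L_m\omega_m^{-1/2}$. This proves \eqref{eq:claim}.

We apply $\mathsf M^2$ to \eqref{eq:rel}. This gives elements $L_\nu\in\mathbb L_2$ and an integer $e\geq0$ such that
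\[
\sum_\nu N_\nu\jmath_\nu L_\nu=0,\qquad\sum_\nu N_\nu L_\nu=\pm2^e\,\Pi.
\]

\emph{Reduction modulo $3$.} Let $\jmath=e^{2i\pi/3}$, and expand each $L_\nu$ in the basis $(\Pi_1,i\Pi_2)$ of $\mathbb L_2$. For the two values of $\Pi$, the first identity gives two linear relations
\[
\mathsf A\begin{pmatrix}\Pi_1\\ i\Pi_2\end{pmatrix}=0,
\]
where $\mathsf A$ is a $2\times2$ matrix with entries in $\ZZ[\jmath]$. In the field $\ZZ[\jmath]/(1-\jmath)=\mathbb F_3$, every $\jmath_\nu$ equals $1$. By the second identity, the reduction of $\mathsf A$ is a diagonal matrix whose diagonal entries are, up to sign, powers of $2$. Hence $\det\mathsf A\neq0$. This forces $\Pi_1=\Pi_2=0$, which is false.

This proves Proposition~\ref{pr:Q}, and with it Theorems~\ref{th:2} and~\ref{th:1}.\qed

\end{document}
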